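\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newcommand{\Zd}{\mathbb Z^d}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\oP}{\overline{\mathbb P}}
\newcommand{\oE}{\overline{\mathbb E}}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\con}{\rightsquigarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Coexistence for the neutral multitype contact process in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the multitype contact process on $\mathbb Z^d$, $d\ge2$, in which all types have the same death rate and the same supercritical birth rate. From any finite initial configuration, all the types present survive together with positive probability, each taking over a cone. This answers a question of Heydenreich, Hirsch and Valesin. We also show that the genealogical tree of a surviving contact process has uncountably many infinite lineages. No assumption is made on the asymptotic shape. The main step is a quantitative proof that distinct exposed faces of this shape are disjoint.
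\end{abstract}

\maketitle

\section{Introduction}

\subsection{The multitype contact process}
The neutral multitype contact process of Neuhauser \cite{Neu} is a Markov process on $\{0,1,\dots,k\}^{\Zd}$. A site in state $0$ is vacant, and a site in state $i\ge1$ holds a particle of type $i$. Every particle dies at rate $1$, and places a child of its own type on each vacant neighbor at rate $\lambda$. The set $\xi_t$ of occupied sites is an ordinary contact process. Throughout, $d\ge2$ and $\lambda$ exceeds the critical value $\lambda_c(\Zd)$.

We use the graphical representation on $\Zd\times\mathbb R$, with recovery marks at rate $1$ and arrows at rate $\lambda$; see \cite{Lig}. A \emph{path} is a nearest-neighbor trajectory, identified with its closed graph in space-time. It is \emph{open} if it jumps only along arrows and meets no recovery mark. We write $a\con b$ if an open path leads from $a$ to $b$, and $a\con\infty$ or $-\infty\con a$ for infinite open paths. A space-time point or vector $a$ has coordinates $(x_a,t_a)$. The origin of $\Zd$ is $o$, and $0=(o,0)$. Finally, $\rho=\P(0\con\infty)$ and $\oP=\P(\,\cdot\mid 0\con\infty)$.

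\subsection{Lineages and the asymptotic shape}
Each particle has a \emph{lineage}. This is the unique open path that leads to it from the initial configuration and jumps only onto vacant sites. The position of the lineage at time $s$ is the \emph{ancestor} of the particle at that time. Types are constant along lineages.

Let $t(x)=\inf\{t:0\con(x,t)\}$. The shape theorem (see \cite[Theorem 3]{GM12}) provides a norm $\mu$, with unit ball $B$, such that $t(jx)/j\to\mu(x)$ $\oP$-almost surely. Moreover, for each $\varepsilon>0$ and $\oP$-almost surely for large $t$, the processes started from $\{o\}$ and from $\Zd$ agree on $(1-\varepsilon)tB$ at time $t$. We write $B^*$ for the set of linear functionals $\ell$ with $\ell\le\mu$. For $\ell\in\partial B^*$, the set $F_\ell=\{v\in B:\ell(v)=1\}$ is an \emph{exposed face} of $B$.

\subsection{Results}
Heydenreich, Hirsch and Valesin \cite[Section 1.5.1]{HHV} asked whether two types, started from one particle each, can both survive when $d\ge2$. The answer is positive for every supercritical rate and any number of types.

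\begin{theorem}[Coexistence]\label{thmCoex}
Let $d\ge2$, $\lambda>\lambda_c(\Zd)$ and $k\ge2$. Start the process from a finite configuration containing all $k$ types. Then, with positive probability, all types are present at all times.

More precisely, there are nonempty open cones $\mathcal C_1,\dots,\mathcal C_k$ such that, with positive probability, the following holds for all large $t$ and all $i$: the set $\{x\in\xi_t\cap\mathcal C_i:|x|\ge t^{4/5}\}$ is nonempty and holds only particles of type $i$.
\end{theorem}

The reason is that the location of a particle determines, up to a face of $B$, the direction of all its distant ancestors.

\begin{theorem}[Straightness of lineages]\label{thmLin}
There is $c>0$ such that the following holds almost surely for the contact process started from a finite set. For all large integers $s$, all $t\ge s^2$ and all $\ell\in B^*$, if
\[
x\in\xi_t,\qquad |x|\ge t^{4/5},\qquad \ell(x)\ge(1-1/s)\mu(x),
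\]
then the ancestor $y$ of $(x,t)$ at time $s$ satisfies $\ell(y)\ge s-s^{1-c}$.

On survival, for every $\ell\in\partial B^*$ there is an infinite lineage $\gamma$ with $\ell(\gamma(s))\ge s-s^{1-c}$ for all large integers $s$, and there are uncountably many infinite lineages.
\end{theorem}

\subsection{Outline of proof and faces of the asymptotic shape}
A lineage that falls well behind the front moves diffusively and never catches up. A lineage that ends far from the origin has therefore traveled at almost maximal speed. With a polynomial error in the shape theorem, its directions at times $r$ and $r^{1+c}$ must lie close to a common face of $B$.

This alone does not suffice. If $B$ were a cube, a lineage could pass from a face to an edge and then to the next face, and lose its initial direction. Our key result excludes this.

\begin{proposition}\label{propFaces}
There are $\theta\in(0,1)$ and $\delta_0>0$ such that, for all $\delta\in[0,\delta_0]$, $p,q\in B^*$ and $v,v'\in B$,
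\[
\min\{p(v'),\,p(v),\,q(v)\}\ge1-\delta\quad\Longrightarrow\quad q(v')\ge1-\delta^\theta .
\]
In particular, two exposed faces of $B$ are either equal or disjoint.
\end{proposition}

Suppose that this fails, so that a flat face ends in a sharp ridge at $v$. We first show that fast paths in direction $v$ stay in a thin tube for a very long time. Translating the tube along the face gives independent tubes, and a path can move from one to the next with a small gain. We then compare with a cylinder in which these tubes are identified. The comparison shows that such moves can be repeated very often at little cost in probability. The resulting paths are faster than the first step allows.

\subsection{Discussion and open problems}
\subsubsection{Earlier work}
In $d=1$, coexistence was proved in \cite{AMP,Val}. For the two-type Richardson model, which has no deaths, it was proved in \cite{HP,GM05,Hof}. These proofs use a random metric that describes both growth and competition. The hitting-time estimate behind them was extended to the contact process in \cite{HHV}, where it is also explained why coexistence does not follow.

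Deducing straightness from the geometry of the limit shape is an idea of Newman \cite{New}. Kordzakhia and Lalley \cite{KL} proved coexistence along such lines in a related model. Both works assume uniform curvature. Differentiability of the shape has recently been announced for two planar percolation models \cite{OAI,JRS}, and paths confined to strips also appear in \cite{JRS}. We use neither these results nor planarity.

Several of our tools are classical. Section~\ref{secConn} combines Marton's coupling \cite{Mar} with a convex hull argument in the spirit of Alexander \cite{Ale}. Lemma~\ref{lemClutter} is McDiarmid's clutter argument \cite{McD}, and comparison with a quotient goes back to \cite{BS}; see also \cite{MS}. Finding a local pattern on an optimal path is the strategy of van den Berg and Kesten \cite{BK}. The renewal structure in Lemma~\ref{lemSlow} is Neuhauser's \cite{Neu}.

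\subsubsection{Open problems}
We do not prove that $B$ is differentiable or strictly convex. Strict convexity would give each lineage constructed in Theorem~\ref{thmLin} an asymptotic direction. It would also be interesting to determine the limiting proportions of the types on the event of coexistence.

\subsection{Organization of the paper}
Section~\ref{secConn} gives a shape theorem with polynomial error. Proposition~\ref{propFaces} is proved in Section~\ref{secFaces}, and the two theorems in Section~\ref{secThm}. The constants $c,C>0$ depend only on $d$ and $\lambda$, and may change from line to line. We write $[x]$ for a lattice point nearest to $x$.

\section{Connection estimates}\label{secConn}

Call a point \emph{$t$-alive} if it starts an open path of duration $t$, and \emph{$t$-fed} if it ends one. We use the following known facts.
\begin{itemize}
\item[(F1)] The probability that an open path from $0$ travels distance $Ct$ within time $t$ is at most $Ce^{-ct}$.
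\item[(F2)] $\P(0\text{ is $t$-alive},\ 0\not\con\infty)\le Ce^{-ct}$. The same holds with time reversed.
\item[(F3)] $\oP(\exists s\ge t:\ \Zd\times\{0\}\con(o,s),\ 0\not\con(o,s))\le Ce^{-ct}$.
\item[(F4)] For $x\ne o$, the \emph{essential hitting time} $\sigma(x)$ satisfies $0\con(x,\sigma(x))$ under $\oP$. The future graphical representation seen from $(x,\sigma(x))$ has law $\oP$ and is independent of $\sigma(x)$. Moreover,
\[
\oE e^{c\sigma(x)}\le e^{C|x|},\qquad \oE\sigma(x)\le\oE t(x)+C.
\]
\end{itemize}
Facts (F1)--(F3) are in \cite[Proposition 5]{GM12}, and the renewal property is \cite[Lemma 8]{GM12}. The exponential moment is from \cite{GM14}, as quoted in the proof of \cite[Lemma 2.1]{HHV}. The last bound follows from \cite[Proposition 1.3]{HHV}.

Define the failure event
\[
\mathcal F(x,t)=\{t(x)>t\}\cup\{-\infty\con(x,t),\ 0\not\con(x,t)\}.
\]
Write $x$ as a sum of nonzero lattice vectors, and let $S$ be the sum of their successive, independent essential hitting times. By (F3) and (F4), for every $r>0$,
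\begin{equation}\label{eqChain}
\oP(\mathcal F(x,t))\le\oP(S>t-r)+Ce^{-cr}.
\end{equation}
In particular, there is $c_0>0$ such that
\begin{equation}\label{eqCrude}
\oP(\mathcal F(x,t))\le Ce^{-ct}\qquad\text{if }|x|\le c_0t .
\end{equation}
Applying the same construction to $jx$ and letting $j\to\infty$ gives
\begin{equation}\label{eqMu}
\mu(x)\le\oE\sigma(x)\le\oE t(x)+C.
\end{equation}

Put $\kappa=1/30$, and call $(x,t)$ \emph{safe} if $\mu(x)\le t-t^{1-\kappa}$. The exponents below are not optimized.

\begin{proposition}\label{propConn}
For large $t$ and all $x\in\Zd$:
\begin{itemize}
\item[(i)] if $\mu(x)>t+t^{3/4}$, then $\P(0\con(x,t))<e^{-t^{1/5}}$;
\item[(ii)] if $(x,t)$ is safe, then $\oP(\mathcal F(x,t))\le e^{-t^{1/5}}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $G_t=\{x:\P(0\con(x,t))\ge e^{-t^{1/5}}\}$. We first show that
\begin{equation}\label{eqGood}
\oE\sigma(x)\le t+t^{3/4}\qquad\text{for }x\in G_t\setminus\{o\},
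\end{equation}
which implies (i) by \eqref{eqMu}.

Cut $[0,t]$ into $m=\lceil t^{3/4}\rceil$ blocks of length $L=t/m$. Let $E$ be the event that $0\con(x,t)$ by a path moving at most $CL$ in each block. By (F1), $\P(E)\ge e^{-t^{1/5}}/2$.

We construct a sample of $\P(\,\cdot\mid E)$ from an ordinary graphical representation, which we call the real one. Fix a large constant $R$ and skip the first $R$ real blocks. To produce the next block of the sample, couple its conditional law maximally with the next unused real block. If the two differ, skip $R$ more real blocks. Let $Z$ be the number of failed couplings. By Pinsker's inequality and the chain rule for relative entropy,
\[
\E Z\le\big(\tfrac m2\log(1/\P(E))\big)^{1/2}\le Ct^{19/40}.
\]

Choose a path realizing $E$ in the sample. In each successfully coupled block, its midpoint gives a point that is $L/2$-alive and $L/2$-fed in the real representation. Two successive such points are either joined by the path itself, or separated by $j\ge1$ failures. In the second case, they are at spatial distance at most $CjL$, and at least $jRL$ apart in time.

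Take $R$ large and use \eqref{eqCrude}, (F2) and a union bound. Outside an event of $\oP$-probability $t^Ce^{-cL}$, the origin is joined to the first of these points, each is joined to the next, and a path from the last reaches $x$. This gives $t(x)\le t+(Z+2)RL$. On the exceptional event we use (F4) and Cauchy--Schwarz. Hence $\oE t(x)\le t+Ct^{29/40}$, and \eqref{eqGood} follows.

Next, we claim that for large $r$ the convex hull of $G_r$ contains $(r-r^{9/10})B$. Fix $\ell\in\partial B^*$, put $\beta=r^{-17/20}$, and let
\[
Z_r=\sum_x\P(0\con(x,r))\,e^{\beta\ell(x)}.
\]
Keeping $\beta$ fixed, the Markov property gives $Z_{jr}\le Z_r^j$. The shape theorem and Harris' inequality give $\liminf_j j^{-1}\log Z_{jr}\ge\beta r$. Thus $Z_r\ge e^{\beta r}$. By (F1), the sites outside $G_r$ contribute $o(1)$ to $Z_r$, and $\#G_r\le Cr^d$. Therefore $\max_{G_r}\ell\ge r-C\beta^{-1}\log r$, which proves the claim.

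Now let $(x,t)$ be safe and take $r=\sqrt t$. By Carath\'eodory's theorem, $x$ is a sum of at most $\mu(x)/(r-r^{9/10})$ elements of $G_r$ and a remainder of norm at most $Cr$. By \eqref{eqGood}, the corresponding sum $S$ has mean at most $\mu(x)+Ct^{19/20}$. It has $O(\sqrt t)$ independent terms, each satisfying $\oE e^{c\sigma/r}\le C$. Bernstein's inequality gives $\oP(S>t-t^{1-\kappa}/2)\le e^{-t^{2/5}}$. Now (ii) follows from \eqref{eqChain}.
\end{proof}

\section{Proof of Proposition~\ref{propFaces}}\label{secFaces}

Let $K$ be a large integer, to be fixed at the end, and let $N=n^K$. It suffices to show that, for all large integers $n$, there are no $p,q\in B^*$ and $v,v'\in B$ with
\begin{equation}\label{eqHyp}
p(v'),\ p(v),\ q(v)\ge1-1/N,\qquad q(v')\le1-1/n .
\end{equation}
We assume \eqref{eqHyp} and derive a contradiction. All estimates are uniform in $p,q,v,v'$. Define two linear functions on space-time by
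\[
P(x,t)=p(x)-t,\qquad Q(x,t)=q(x)-t .
\]
Thus motion with velocity $v$ almost preserves both $P$ and $Q$, while motion with velocity $v'$ almost preserves $P$ and decreases $Q$.

A quantity is \emph{polynomial} if it is at most $n^C$, with $C$ independent of $K$. A probability is \emph{negligible} if it is $o(n^{-A})$ for every $A$, and the complementary probability is \emph{overwhelming}. A \emph{lattice point} is a point of $\Zd\times\mathbb Z$. A path between lattice points is \emph{tame} if in each interval $[j,j+1]$ it stays within distance $n$ of its position at time $j$. By (F1), with overwhelming probability all open paths between lattice points within distance $N^2$ of $0$ are tame.

\subsection{Confinement}
The first lemma says that a moderately unlikely connection can be made likely by trying several independent copies of the region containing it. Put $H=\lceil\log^2n\rceil$.

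\begin{lemma}\label{lemReplica}
Let $a,z$ be lattice vectors with $0\le t_a\le N$, $n^5\le t_z\le N$ and $\mu(x_z)\le t_z-3t_z^{1-\kappa}$. Let $U$ be a space-time region whose translates $U+jz$, $j\in\mathbb Z$, are disjoint. Suppose that, with probability at least $e^{-H}$, there is a tame open path from $0$ to $a$ inside $U$. Then $P(a+10Hz)\le C$ and $Q(a+10Hz)\le C$.
\end{lemma}

\begin{proof}
If $t_a<n$, then $|x_a|\le n^2$ and the claim is immediate. Otherwise cut $[0,t_a]$ into blocks of integer lengths between $n$ and $2n$. Let $E$ be the event in the statement. It depends only on the recovery marks in $U$ and the arrows issued from $U$. Let $\psi_i$ be its conditional probability given the first $i$ blocks. The regions $U+jz$, $1\le j<10H$, provide independent copies of the configuration in $U$. We use them in successive trials to assemble a configuration in $E$.

Suppose that $i$ blocks have been chosen, with $\psi_i=\psi>0$. In trial $j$, append blocks from copy $j$. Stop at the first index $i'\ge i$ at which either all blocks are filled, or $\psi_{i'+1}\ge2\psi$ has positive conditional probability. The stopped martingale is bounded by $2\psi$, so $\psi_{i'}>0$ with probability at least $1/2$. In that case the trial succeeds. We keep the appended blocks and, if a block remains to be filled, add one \emph{artificial} block for which $\psi_{i'+1}\ge2\psi$. If the trial fails, we discard its blocks.

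Since $\psi_0\ge e^{-H}$, at most $2H$ successes are needed. So with overwhelming probability we obtain a configuration in $E$. Choose a path realizing $E$ in it. For a block taken from copy $j$, the midpoint of the path, translated by $jz$, is $n/2$-alive and $n/2$-fed in the real representation.

Successive such points from the same trial are joined by the path. Successive points from trials $j<j'$ are separated by at most $j'-j$ artificial blocks. Their difference is therefore $(j'-j)(z+O(n^2))$, which is safe. The same holds for the step from $0$ to the first point, and from the last point to $b=a+10Hz$.

By Proposition~\ref{propConn}(ii), (F2) and a union bound, $t(x_b)\le t_b$ with overwhelming $\oP$-probability. By (F4) and Cauchy--Schwarz, $\oE t(x_b)\le t_b+1$. Hence $\mu(x_b)\le t_b+C$ by \eqref{eqMu}, and the claim follows since $p,q\le\mu$.
\end{proof}

Let $W$ be an integer with $n^{240}\le W\le\sqrt N$, and put $V=W^{1-\kappa/2}$, so that $W/V\ge n^4$. We cut a tame path into \emph{$W$-pieces}. A piece ends at the first integer time at which the changes since its start satisfy $|\Delta P|\ge V$ or $|\Delta Q|\ge W$. The last piece may be incomplete. Throughout a piece, $|\Delta P|\le2V$ and $|\Delta Q|\le2W$.

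\begin{lemma}\label{lemPieces}
With overwhelming probability, the following holds for every open path from $0$ to a lattice point $a$ with $t_a\le N$. Each $W$-piece has total changes $\Delta P\le V/n^2$ and $\Delta Q\le W/n^2$. If $j$ pieces are complete, then
\begin{equation}\label{eqPieces}
\frac{P(a)}V+\frac{Q(a)}W\le\frac{1-j}2 .
\end{equation}
\end{lemma}

\begin{proof}
By a union bound, we need only consider displacements $b$ that are realized with probability at least $e^{-H}$ by a tame open path in $\{|P|\le2V,\ |Q|\le2W\}$. We apply Lemma~\ref{lemReplica} twice.

First take $U=\{|Q|\le2W\}$, $t_z=5nW$ and $x_z=[(t_z-4t_z^{1-\kappa})v']$. By \eqref{eqHyp}, $Q(z)<-4W$ and $P(z)\ge-5t_z^{1-\kappa}$. Hence $P(b)\le CH(nW)^{1-\kappa}\le V/n^2$.

Next take $U=\{|P|\le2V\}$ and $z=(o,\lceil5V\rceil)$. This gives $Q(b)\le CHV\le W/n^2$.

A complete piece therefore has $\Delta P\le-V$ or $\Delta Q\le-W$, and lowers $P/V+Q/W$ by at least $1/2$. The last piece raises it by at most $1/2$.
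\end{proof}

We also need to know that a long path is mostly near connections of polynomial probability. Let $\tau_D(a)$ be the probability that there is a tame open path from $0$ to $a$ along which $|Q|\le D$. Put $C_0=6d+9$. A pair $(b,b')$ of lattice points is \emph{$(D,M)$-rare} if it is joined by a tame open path along which $|Q-Q(b)|\le D$, and if $t_{b'}-t_b\le M$ and $\tau_D(b'-b)<M^{-C_0}$.

\begin{lemma}\label{lemRare}
Fix $D>0$ and integers $M\ge n$ and $T\ge M^4$. With overwhelming probability, for every tame path $\gamma$ from $0$ of duration $T$, there are at most $T/M$ integers $t\in[0,T]$ such that a $(D,M)$-rare pair starts at time $t$ within distance $M^2$ of $\gamma(t)$.
\end{lemma}

\begin{proof}
Let $j=\lceil T/M^3\rceil$. Tile space by cubes of side $nM^3$, and record the cube containing $\gamma$ at each multiple of $M^3$. There are at most $3^{dj}$ possible records. Fix one, and cut time into windows of length $M$. Call a window bad if a rare pair starts in it within distance $CnM^3$ of the last recorded cube.

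By a union bound, a window is bad with probability at most $CM^{6d+2-C_0}\le M^{-6}$. Windows of equal parity are independent. So $2j$ or more windows are bad with probability at most $2(2eM^{-4})^j$. This remains negligible after summing over records, and $2jM\le T/M$.
\end{proof}

From now on, fix
\[
W=n^{240},\qquad T=\lfloor N^\kappa\rfloor,\qquad \Sigma=\{|P|\le2V,\ |Q|\le2W\}.
\]
Given any polynomial quantity, we can make $T$ much larger than it by increasing $K$. A \emph{line} is a tame path from $0$ of duration $T$ inside $\Sigma$.

\begin{lemma}\label{lemTube}
{\rm(a)} An open line exists with probability at least $N^{-C}$.

{\rm(b)} There is a lattice vector $u$ such that $t_u$ and $1/\tau_{5W}(u)$ are polynomial, and
\[
P(u)\ge1,\qquad -5W\le Q(u)\le-W/2 .
\]
\end{lemma}

\begin{proof}
(a) The point $a=([(N-2N^{1-\kappa})v],N)$ is safe. By Proposition~\ref{propConn} and Harris' inequality, $\P(0\con a)\ge\rho^2/2$. Since $P(a),Q(a)\ge-3N^{1-\kappa}$, \eqref{eqPieces} shows that a path to $a$ has at most $N^{1-\kappa}$ pieces. One of them lasts at least $T$. A union bound over its starting point proves (a).

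(b) Use $v'$ in place of $v$, so that $P(a)\ge-3N^{1-\kappa}$ and $Q(a)\le-N/n+C$. Fix a realization with an open path from $0$ to $a$ in which Lemmas~\ref{lemPieces} and~\ref{lemRare} hold, the latter with $D=2W$, $M=W^3$ and duration $N$.

The number $j$ of pieces is at least $N/(3nW)$, so $N^{1-\kappa}=o(j)$. Every piece has $\Delta P\le V/n^2$. Hence only $o(j)$ pieces have $\Delta P\le-V$, and all but $o(j)$ have $\Delta Q\le-W$. Discard the pieces that last longer than $W^3$ or whose endpoints form a rare pair. There are at most $2N/W^3=o(j/W)$ of them. Among the remaining pieces, the average of $\Delta P$ is thus at least $-1$, and at least half have $\Delta Q\le-W$.

Let $u_1$ be a displacement maximizing $P$ among the remaining pieces with $\Delta Q\le-W$. Let $u_2$ maximize $P$ among all remaining pieces. Then $(P(u_1)+P(u_2))/2$ is at least the average, so $P(u_1+u_2)\ge-2$. Also $Q(u_2)\le W/n^2$, and $\tau_{2W}(u_i)\ge W^{-3C_0}$.

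Since $p(v)\ge1/2$, there is $y\in\Zd$ with $|y|\le C$ and $p(y)\ge4$. The displacement $(y,1)$ is realized with probability at least $c$ by a path of bounded range. Take $u=u_1+u_2+(y,1)$ and concatenate.
\end{proof}

\subsection{Passing to a cylinder}
Put $m=10^4$ and $w=mu$. Let $\tP$ be the law of the $w$-periodic graphical representation, obtained by repeating the Poisson processes of a fundamental domain. Since $|Q(w)|\ge5000W$, we may couple it with the ordinary representation so that the two agree on $\{|Q|<2500W\}$.

A \emph{diagram} is a finite union of paths. It is open if all these paths are open. Two diagrams \emph{meet} if they intersect modulo $w$. An event is increasing if it is preserved by adding arrows and removing recovery marks. Harris' inequality holds under $\tP$. The families below are Borel, and lie in a bounded region modulo $w$; in (a) they lie in a bounded region.

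\begin{lemma}\label{lemClutter}
{\rm(a)} Let $\mathcal A$ be a family of paths $\pi$ with $\pi\cap(\pi+jw)=\varnothing$ for all $j\ne0$. Then the probability that some path in $\mathcal A$ is open is at most as large under $\tP$ as under $\P$.

{\rm(b)} Let $\mathcal A,\mathcal B$ be families of diagrams. The $\tP$-probability that there are open $\alpha\in\mathcal A$ and $\beta\in\mathcal B$ that do not meet is at most
\[
\tP(\text{some }\alpha\in\mathcal A\text{ is open})\;\tP(\text{some }\beta\in\mathcal B\text{ is open}).
\]
\end{lemma}

\begin{proof}
Cut the time lines into cells of length $2^{-i}$. The content of a cell consists of its recovery marks and outgoing arrows. Suppose that each cell of the quotient comes in several copies. Consider a union of increasing events, each depending on at most one copy of each cell.

Making the copies of one cell independent, rather than equal, can only increase the probability of this union. Indeed, given all other cells, the union has the form $\bigcup_j\{\text{copy }j\text{ lies in }A_j\}$ with $A_j$ increasing. Harris' inequality says that $\bigcap_jA_j^c$ has probability at least the product of the probabilities of the $A_j^c$. We may repeat this cell by cell.

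For (a), the copies are the translates by multiples of $w$. For (b), take one copy for $\alpha$ and one for $\beta$. In both cases, restrict first to the paths or pairs for which the required disjointness holds at the level of cells. Then let $i\to\infty$, using that disjoint compact sets are at positive distance.
\end{proof}

Let $z$ be a lattice point with $|Q(z)|\le2W$. A \emph{ring at $z$} is a tame $w$-periodic path through all the points $z+iu$, $i\in\mathbb Z$, with $|Q-Q(z+iu)|\le5W$ between $z+iu$ and $z+(i+1)u$. By Harris' inequality, an open ring at $z$ exists with $\tP$-probability at least $h^m$, where $h=\tau_{5W}(u)$. A ring can visit $\Sigma$ only between $z-20u$ and $z+20u$, and $|Q|\le107W$ on that portion.

Put $M_1=10t_w$; tameness gives $M_1\ge n$. Let $M_2\ge M_1$ be a polynomial integer, to be chosen later. A pair $(z,z')$ of lattice points with times in $[0,T]$ is \emph{admissible} if
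\[
|Q(z)|,|Q(z')|\le2W,\qquad M_1\le t_{z'}-t_z\le M_2,\qquad |x_{z'}-x_z|\le2n(t_{z'}-t_z).
\]
Its \emph{interval} is $[t_z-M_1,t_{z'}+M_1]$. A \emph{rung} for this pair is a tame path from $z+w/2-20u$ to $z'+w/2+20u$ along which $Q$ stays within $250W$ of its initial value. An open rung exists with probability $\tau_{250W}(z'-z+40u)$. On a rung, $|Q-Q(w)/2|\le400W$. Thus a rung lies on the far side of the cylinder and meets no line.

A \emph{detour} of a line $\gamma$ consists of an admissible pair $(z,z')$, rings at $z$ and at $z'$ that both meet $\gamma$, and a rung. Put $j_0=W^{120}$. A \emph{decorated line} is a line together with at most $j_0$ detours whose intervals are disjoint. Its \emph{value} is one plus the number of its detours. Let $J$ be the largest value of an open decorated line, with $J=0$ if there is none. Lemma~\ref{lemTube}(a) gives $\tP(J\ge1)\ge N^{-C}$.

\begin{lemma}\label{lemBounded}
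The probability $\tP(J=j_0+1)$ is negligible.
\end{lemma}

\begin{proof}
Take an open line $\gamma$ with $j_0$ open detours. For each detour, let $y$ and $y'$ be points where its two rings intersect $\gamma$. Its \emph{connector} follows the first ring from $y$ to $z+w/2-20u$, then the rung, and then the second ring from $z'+w/2+20u$ to $y'+w$. Follow $\gamma$ to the first connector and take it, then follow $\gamma+w$ to the translate of the second connector, and so on. This gives an open path $\pi$ from $0$ to a point $a\in\Sigma+j_0w$, with $t_a=T+j_0t_w\le N$.

We check that $\pi$ contains no two distinct points that are congruent modulo $w$. On a connector, $Q(w)-107W\le Q\le107W$. Its points with $Q\ge-107W$ lie on the first ring, at times in $[t_y,t_z+t_w]$. Its points with $Q\le Q(w)+107W$ lie on the second ring; after subtracting $w$, their times are in $[t_{z'}-t_w,t_{y'}]$. These two time intervals are disjoint. Both lie in $[t_y,t_{y'}]$, which is the stretch of $\gamma$ that $\pi$ omits. So a connector has no two congruent points, and it meets the retained parts of $\gamma$ only where it joins them. Different connectors do not meet, since the intervals of their detours are disjoint.

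By Lemma~\ref{lemClutter}(a), it remains to show that an open path to such a point $a$ has negligible probability under $\P$. Apply \eqref{eqPieces} with $W'=W^{120}$ and $V'=(W')^{1-\kappa/2}=W'/W^2$. With overwhelming probability, it forces $P(a)+Q(a)/W^2\le V'$. However,
\[
P(a)+Q(a)/W^2\ge j_0m(1-5/W)-2V-1>V'. \qedhere
\]
\end{proof}

\subsection{Finding many detours}
We finish by showing that $J$ cannot be as small as Lemma~\ref{lemBounded} says. The following inequality is the tool.

\begin{lemma}\label{lemMeet}
Let $\mathcal B$ be a family of diagrams, and let $X$ be the event that one of them is open. Let $J^X\ge J$ be an increasing random variable that equals $J$ on $X$. Let $Y$ be the event that $X$ occurs, $J\ge1$, and every open decorated line of value $J$ meets every open diagram in $\mathcal B$. Then
\[
\tP(X)\,\tP(J^X>J)\le(j_0+1)\,\tP(Y).
\]
\end{lemma}

\begin{proof}
Let $J^\circ$ be the largest value of an open decorated line that fails to meet some open diagram in $\mathcal B$, with $J^\circ=0$ if there is none. Summing Lemma~\ref{lemClutter}(b) over the possible values gives $\tE[J^\circ;X]\le\tP(X)\tE J$. Harris' inequality gives $\tE[J;X]=\tE[J^X;X]\ge\tP(X)\tE J^X$. Subtract, and note that $X\cap\{J>J^\circ\}=Y$.
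\end{proof}

\begin{proof}[Proof of Proposition~\ref{propFaces}]
We count under the law $\tP(\,\cdot\mid J\ge1)$, whose expectation we denote by $\widehat\E$. Negligible events remain negligible under this law. Choose measurably an open decorated line of value $J$, and call its line $\gamma$. Two deterministic bounds will be used.
\begin{itemize}
\item For all but $Cj_0M_2$ integers $t$, the interval $[t-M_1,t+M_2+M_1]$ avoids the intervals of the chosen detours. Call these times \emph{free}.
\item At most $\Lambda=j_0(CnM_2)^{2d+2}$ admissible pairs have a ring or rung that meets a chosen detour. This follows from tameness.
\end{itemize}
Call an integer $t\in[0,T]$ a \emph{crossing time} if $\gamma$ meets an open ring at some point $z$ with $t_z=t$. Such a point $z$ is within distance $42nt_u$ of $\gamma(t)$.

\smallskip
\emph{Step 1: there are many crossing times.}
Consider the admissible pairs with $t_{z'}-t_z=M_1$ and $\tau_{4W}(z'-z)\ge M_1^{-C_0}$. For such a pair, let $\mathcal B$ consist of the diagrams made of a ring at $z$, a ring at $z'$ and a rung. A rung can be built from twenty steps $u$, one step $z'-z$ and twenty more steps $u$. So Harris' inequality gives
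\[
\tP(X)\ge h^{2m+40}M_1^{-C_0}.
\]

Consider the open decorated lines that have fewer than $j_0$ detours, whose intervals avoid that of $(z,z')$, and whose line passes through $z$ and $z'$. Let $J^X$ be the maximum of $J$ and of the values of these decorated lines increased by one. This variable is increasing. It equals $J$ on $X$, since a detour can then be added.

By Lemmas~\ref{lemRare} and~\ref{lemBounded}, with overwhelming probability $J\le j_0$ and there are at least $T/2$ free times $t$ for which the points of $\gamma$ at times $t$ and $t+M_1$ form a pair of this kind. For all these pairs, $J^X>J$. Summing Lemma~\ref{lemMeet} over pairs, we obtain
\[
\widehat\E\,\#\{\text{pairs for which $Y$ occurs}\}\ge\frac{h^{2m+40}M_1^{-C_0}}{3(j_0+1)}\,T .
\]
Except for at most $\Lambda$ pairs, $Y$ forces one of the two rings to meet $\gamma$. Each crossing time accounts for at most $(CnM_1)^{2d}$ pairs. Hence there is a polynomial integer $M_3\ge100M_1$, not depending on $M_2$, such that for $K$ large
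\begin{equation}\label{eqCross}
\widehat\E\,\#\{\text{crossing times}\}\ge T/M_3 .
\end{equation}
We now fix $M_2=M_3^2$.

\smallskip
\emph{Step 2: crossing times give detours.}
Discard the crossing times that are not free or are smaller than $M_1$. Also discard those $t$ with no crossing time in $[t+M_1,t+M_2]$. There are at most $M_1(T/M_2+2)$ of the latter, since each interval of length $M_2$ contains at most $M_1$ of them. Each remaining time $t$ gives an admissible pair $(z,z')$ with $t_z=t$ and with open rings at $z$ and $z'$ meeting $\gamma$.

Following the first ring, then $\gamma$, and then the second ring, we obtain an open path from $z-20u$ to $z'+20u$ inside $\{|Q|\le107W\}$. It is also open in the ordinary representation, and so it is tame with overwhelming probability. Apply Lemma~\ref{lemRare} with $D=250W$ and $M=2M_2$. After discarding at most $T/M_2$ more times, all our pairs satisfy
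\begin{equation}\label{eqRung}
\tau_{250W}(z'-z+40u)\ge(2M_2)^{-C_0}.
\end{equation}
By \eqref{eqCross}, the expected number of pairs left is at least $T/(2M_3)$.

For each admissible pair satisfying \eqref{eqRung}, now let $\mathcal B$ be the family of its rungs. Thus $\tP(X)\ge(2M_2)^{-C_0}$. Define $J^X$ as in Step~1, except that the line is required to meet open rings at $z$ and $z'$ rather than pass through these points. Again $J^X$ is increasing and equals $J$ on $X$. On $\{J\le j_0\}$, every pair left above has $J^X>J$.

On the other hand, a rung cannot meet $\gamma$. So $Y$ requires it to meet a chosen detour, and this happens for at most $\Lambda$ pairs. Summing Lemma~\ref{lemMeet} gives
\[
(2M_2)^{-C_0}\,\frac T{3M_3}\le(j_0+1)\Lambda .
\]
Hence $T$ is polynomial. Since $T=\lfloor n^{\kappa K}\rfloor$, this is false for $K$ large, and \eqref{eqHyp} is impossible.

Taking $n=\lfloor\delta^{-1/K}\rfloor$ proves the proposition with $\theta=1/(2K)$. The case $\delta=0$ follows by letting $\delta\downarrow0$. It says that $F_p\subset F_q$ whenever $F_p\cap F_q\ne\varnothing$, and equality follows by symmetry.
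\end{proof}

\section{Proof of Theorems~\ref{thmCoex} and~\ref{thmLin}}\label{secThm}

\subsection{Proof of Theorem~\ref{thmLin}}
We first show that lineages are slow in the stationary process $\bar\xi_t=\{x:-\infty\con(x,t)\}$. A lineage of the growing process therefore has a fast phase near the front, followed by a slow phase. During the fast phase we control its direction by applying Proposition~\ref{propFaces} repeatedly.

\begin{lemma}\label{lemSlow}
Given $o\in\bar\xi_0$, let $\gamma$ be the lineage of $0$ in $\bar\xi$. Then $|\gamma(-r)|>r^{2/3}$ has probability at most $Ce^{-r^c}$.
\end{lemma}

\begin{proof}
If $0$ is $s$-fed, let $Y_s$ be the ancestor of $0$ at time $-s$ in the process started from $\Zd$ at time $-s$. It depends only on the time interval $[-s,0]$. If $Y_s\in\bar\xi_{-s}$, then this lineage is part of $\gamma$, because a site that is vacant in the larger process is vacant in $\bar\xi$.

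Start with $s_1=1$. Trial $i$ succeeds if $Y_{s_i}\in\bar\xi_{-s_i}$. Otherwise let $s_{i+1}$ be the first integer such that $(Y_{s_i},-s_i)$ is not $(s_{i+1}-s_i)$-fed. These are stopping times for the reversed filtration. Each trial succeeds with probability $\rho$, and by (F2) the failed trials have durations with exponential tails. Up to a null set, some trial succeeds if and only if $o\in\bar\xi_0$.

Let $(Y,-S)$ be the successful point. By the strong Markov property, the past seen from it is independent of $(Y,S)$, and is again conditioned on $o\in\bar\xi_0$. Both $S\ge1$ and $Y$ have exponential tails, and $Y$ is centered by reflection symmetry. Iterating, $\gamma$ passes through the points of a random walk with these increments.

Outside probability $Ce^{-r^c}$, the first $r+1$ spatial partial sums are at most $r^{2/3}/2$ and all the corresponding time increments are at most $\sqrt r$. The motion between renewals is controlled by (F1).
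\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmLin}]
We work on the event of survival. By Borel--Cantelli, there is almost surely an integer $t_0$, which we may take as large as needed, such that the following hold for all integers $t\ge t_0$.
\begin{itemize}
\item[(E1)] Every open path $\gamma$ from the initial set moves at most $\sqrt t$ during $[t,t+1]$. It satisfies $\mu(\gamma(t)-\gamma(s))\le t-s+t^{3/4}$ for all integers $0\le s\le t$. In particular, $\mu(\gamma(t))\le t+2t^{3/4}$.
\item[(E2)] During $[t,t+1]$, the processes $\xi$ and $\bar\xi$ agree on $\{x:\mu(x)\le t-3t^{1-\kappa}\}$.
\item[(E3)] For integers $r\in[\sqrt t,t]$, every lineage of $\bar\xi$ ending at time $t$ in $2tB$ has displacement at most $r^{2/3}$ over the preceding time $r$.
\item[(E4)] Every ball of radius $\sqrt t$ centered in $tB$ contains a site that is occupied in $\bar\xi$ throughout $[t,t+1]$.
\end{itemize}
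Here (E1) and (E2) follow from Proposition~\ref{propConn}, (F1) and (F2), and (E3) follows from Lemma~\ref{lemSlow}. For (E4), choose $\lfloor t^{1/4}\rfloor$ sites in the ball at mutual distances at least $ct^{1/4}$. Independently and with probability at least $c$, each ends at time $t$ an open path of duration $t^{1/5}$ and range $Ct^{1/5}$, and has no recovery mark in $[t,t+1]$. Then apply (F2).

Let $s,t,x,\ell$ be as in the theorem, with $s$ large, and let $\gamma$ be the lineage of $(x,t)$. By (E1), replacing $t$ by $\lfloor t\rfloor$ moves $x$ by at most $\sqrt t$. This is absorbed by the errors below, so we take $t$ to be an integer.

\smallskip
\emph{The slow phase.}
Put $\alpha=1-\kappa/2$ and $D(r)=r-\mu(\gamma(r))$. Let $e$ be the first integer $r\in[t_0,t]$ with $D(r)\ge r^\alpha$, and let $e=t$ if there is none.

Suppose that $D(r)\ge r^\alpha$, and put $r'=r+\lceil r^{3/5}\rceil$. By (E1), $\gamma$ stays in the region of (E2) from time $r$ to time $\min(r',t)$. So it follows a lineage of $\bar\xi$ there. If $r'\le t$, then (E3) gives $D(r')\ge D(r)+(r'-r)/2\ge(r')^\alpha$. By induction, $\gamma$ follows a lineage of $\bar\xi$ on all of $[e,t]$.

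Using (E3), or (E1) if $t-e<\sqrt t$, we obtain $\mu(x-\gamma(e))\le2t^{3/4}$. Since $|x|\ge t^{4/5}$ and $t\ge s^2$, it follows that $e\ge ct^{4/5}>s$ and
\begin{equation}\label{eqEntry}
\ell(\gamma(e))\ge(1-s^{-1/20})\,\mu(\gamma(e)).
\end{equation}

\smallskip
\emph{The fast phase.}
For integers $r\in[s,e]$, we have $D(r)\le2r^\alpha$. Put $v_r=\gamma(r)/\mu(\gamma(r))$, and choose $\ell_r\in B^*$ with $\ell_r(v_r)=1$. For $r<r'$, define $\Delta(r,r')=1-\ell_{r'}(v_r)$. If $r'\le r^{1+\kappa/4}$, then (E1) gives
\[
\ell_{r'}(\gamma(r))\ge\mu(\gamma(r'))-\mu(\gamma(r')-\gamma(r))\ge r-3(r')^\alpha\ge r-3r^{1-\kappa/4}.
\]
Hence $\Delta(r,r')\le r^{-\kappa/5}$ in this range. For $r<r'<r''$, apply Proposition~\ref{propFaces} with $p=\ell_{r'}$, $q=\ell_{r''}$, $v=v_{r'}$ and $v'=v_r$. It gives
\begin{equation}\label{eqMerge}
\Delta(r,r'')\le\max\{\Delta(r,r'),\Delta(r',r'')\}^\theta,
\end{equation}
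provided that the maximum is at most $\delta_0$.

Let $r_0=s$ and $r_{j+1}=\min(\lfloor r_j^{1+\kappa/4}\rfloor,e)$, until $e$ is reached. The $j$th link $(r_j,r_{j+1})$ satisfies
\[
-\log\Delta(r_j,r_{j+1})\ge\tfrac\kappa5(1+\tfrac\kappa5)^j\log s .
\]
We merge the links by \eqref{eqMerge} in the following order. For each $i\ge0$, merge the links with $2^i-1\le j<2^{i+1}-1$ along a binary tree of depth at most $i$. Then merge the resulting groups, from the last to the first. A link in group $i$ takes part in at most $2i+1$ merges. Therefore $\Delta(s,e)\le s^{-c_1}$, where
\[
c_1=\frac\kappa5\,\inf_{i\ge0}\theta^{2i+1}\Big(1+\frac\kappa5\Big)^{2^i-1}>0 .
\]
All intermediate values obey the same bound, so every merge is permitted when $s$ is large.

Finally, apply Proposition~\ref{propFaces} with $p=\ell_e$, $q=\ell$, $v=v_e$ and $v'=v_s$, using \eqref{eqEntry}. This gives $\ell(v_s)\ge1-s^{-c}$. Since $\mu(\gamma(s))\ge s-2s^\alpha$, the first assertion follows after decreasing $c$.

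\smallskip
\emph{Infinite lineages.}
Let $\ell\in\partial B^*$ and $v\in F_\ell$. By (E2) and (E4), for large $t$ there is a particle within distance $\sqrt t$ of $tv/2$. For each fixed large $s$, the first assertion applies to these particles once $t$ is large. There are finitely many lineages up to any given time, so a diagonal argument yields the required infinite lineage $\gamma$.

By (E1), all limit points of $\gamma(s)/s$ lie in $F_\ell$. By Proposition~\ref{propFaces}, the exposed faces partition $\partial B$ into at least two compact sets. Since $d\ge2$, the set $\partial B$ is compact and connected. By Sierpi\'nski's theorem \cite{Sie}, such a partition is uncountable. Different faces give different lineages.
\end{proof}

\subsection{Proof of Theorem~\ref{thmCoex}}
It remains to place the $k$ types on the ancestors of $k$ different directions.

\begin{proof}[Proof of Theorem~\ref{thmCoex}]
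Choose $\ell_1,\dots,\ell_k\in\partial B^*$ with pairwise disjoint faces. By compactness, for large $s$ the caps
\[
\Gamma_i=\{y:\mu(y)\le s+2s^{3/4},\ \ell_i(y)\ge s-s^{1-c}\}
\]
are pairwise disjoint. Put $\mathcal C_i=\{x:\ell_i(x)>(1-1/s)\mu(x)\}$.

Run a contact process from $\{o\}$. By Theorem~\ref{thmLin}, (E1), (E2) and (E4), we can fix a large $s$ and a finite set $A$ such that the following event has positive probability. First, $\xi_s=A$. Second, for all large $t$ and all $i$, there are particles in $\mathcal C_i$ with $|x|\ge t^{4/5}$, and all of them descend from $A\cap\Gamma_i$ at time $s$. Given $\xi_s=A$, the second property depends only on the graphical representation after time $s$.

Color $A\cap\Gamma_i$ with type $i$, and the rest of $A$ with type $1$. By the Markov property, it suffices to show that the multitype process is in this configuration at time $s$ with positive probability. For this we need only exhibit a finite sequence of allowed births and deaths leading to it.

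Kill all but one particle of each type. A particle can be moved to a vacant neighbor by a birth followed by a death. Move the $k$ particles parallel to the first axis, rightmost first, to sites far to the right of $A$ and far from each other. Then fill the sites of $A$ in increasing order of their first coordinate. Each site is reached from the right by a moving child of the appropriate parent; since $d\ge2$, this child can pass around the other parents. Finally, kill the $k$ parents.

A type that has disappeared never returns. So on the resulting event all types are present at all times.
\end{proof}

\end{document}
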